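\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\GRT}{\mathbf{GRT}}
\newcommand{\grt}{\mathfrak{grt}}
\newcommand{\GC}{\mathsf{GC}}
\newcommand{\Def}{\mathbf{Def}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
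\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Tpoly}{\mathcal{T}_{\mathrm{poly}}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\ma}{\mathfrak{a}}
\newcommand{\pa}{\partial}
\newcommand{\om}{\omega}
\newcommand{\ga}{\gamma}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\ve}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\wt}{\widetilde}
\newcommand{\hG}{\widehat{\Gamma}}
\newcommand{\bul}{\bullet}

\title{The Grothendieck--Teichm\"uller group, periods,\\
and the extended moduli of projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Dolgushev, Rogers and Willwacher constructed an action of the
Grothendieck--Teichm\"uller Lie algebra on the extended moduli space of a smooth
variety and computed its linear part. We study the full nonlinear action for
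complex projective varieties. We prove that the period map of the extended moduli
space is always equivariant, where the group acts on de Rham cohomology through the
odd components of the Chern character. For Calabi--Yau varieties we deduce that the
action is linear in flat coordinates, preserves the Frobenius structure, and factors
through the abelianization. In contrast, we prove that projective spaces detect the
entire cohomology of Kontsevich's graph complex, and that the
Grothendieck--Teichm\"uller group acts faithfully on the collection of their
extended moduli spaces.
\end{abstract}

\tableofcontents

\section{Introduction}

The pro-unipotent Grothendieck--Teichm\"uller group $\GRT$ was defined by
V. Drinfeld \cite{Dr} as a group of symmetries of associators. Its Lie algebra
$\grt$ is graded by weight. By a theorem of F. Brown \cite{Br}, it contains a free
Lie algebra on elements $\sigma_3,\sigma_5,\dots$ of odd weights. T. Willwacher
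\cite{W} identified $\grt$ with the zeroth cohomology of M. Kontsevich's graph
complex $\GC$ \cite{K-conj}.

Let $X$ be a smooth complex projective variety. The sheaf $\Tpoly$ of polyvector
fields on $X$ governs a formal deformation problem $\cM_X$, the extended moduli
space \cite{BK}, \cite{Man}, whose tangent space is $H^{\bul}(X,\Tpoly)$. In
\cite{K-mot}, M. Kontsevich predicted that $\GRT$ acts on $\cM_X$ and that this
action is tied to the odd components $\ch_n(X)$ of the Chern character.
V. Dolgushev, C. Rogers and T. Willwacher \cite{DRW} constructed a map $\Theta$ from
$\GC$ to the deformation complex of $\Tpoly$, which provides such an action. They
proved that $\sigma_n$ acts on the tangent space by a non-zero multiple of the
contraction with $\ch_n(X)$.

This describes the action only to first order at the base point. Contractions
commute with each other, so the first order does not see $[\grt,\grt]$. Two questions
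remain. In what sense does the Chern character govern the nonlinear action? Does the
non-abelian part of $\GRT$ act on projective varieties at all? In this paper, we
answer both.

A point $S$ of $\cM_X$ has a period $\Per(S)$. This is a semi-infinite subspace of
$H^{\bul}(X,\C)[u^{\pm1}]$ which deforms the Hodge filtration \cite{Bar}. We prove
(Theorem \ref{thm:period}) that, for every $X$, every $S$ and every $g\in\GRT$,
\begin{equation}\label{intro}
\Per(g\cdot S)=\hG_g(X)\cdot\Per(S)\,,\qquad
\hG_g(X)=\exp\Big(\sum_{n\ge3\ \mathrm{odd}}c_n(g)\,u^{-n}\ch_n(X)\Big).
\end{equation}
Here the $c_n$ are additive characters of $\GRT$ which do not depend on $X$. The
class $\hG_g(X)$ has the shape of the odd part of the Gamma class \cite{KKP}, with
$c_n(g)$ in place of the zeta values.

For a Calabi--Yau variety, equation \eqref{intro} determines the action completely
(Theorem \ref{thm:CY}). In the flat coordinates on $\cM_X$, the element $g$ acts by
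the \emph{linear} map $\exp\big(\sum c_n(g)\ch_n(X)\big)$. Thus Kontsevich's
prediction holds to all orders, with no correction terms. It also follows that the
odd components of the Chern character are infinitesimal symmetries of the whole
Frobenius manifold $\cM_X$. The theorem of \cite{DRW} that they are derivations of
the cup product is, for these varieties, the value of this statement at the origin.

In general, the action is far from abelian. We prove (Theorem \ref{thm:faithful})
that every non-zero class in $H^{\bul}(\GC)$ of loop order $w$ has a non-zero image
under $\Theta$ for $X=\bbP^d$, as soon as $d\ge 9(w-1)$. Moreover, every element
$g\neq1$ of $\GRT$ moves a point of $\cM_{\bbP^d}$ for all large $d$. So $\GRT$ acts
faithfully on the extended moduli of projective spaces, although it acts trivially on
their tangent spaces.

We note two limitations. The results on periods concern $H^0(\GC)$, and we do not
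determine how the higher graph cohomology acts on a Calabi--Yau variety. The points
of $\cM_{\bbP^d}$ which we exhibit are defined over differential graded Artin
algebras.

\paragraph*{Related results}
Nonlinear actions of $\GRT$ on polyvector fields of real manifolds were studied by
C. Jost \cite{Jost} and by J. Alm and S. Merkulov \cite{AM}. Characteristic classes
correct the formality morphisms for Hochschild chains \cite{CRV}, \cite{W-char}, and
the compatibility of a formality morphism with the Gauss--Manin connection is proved
in \cite{CFW}. These results are the closest relatives of \eqref{intro} that we know.
Our proof does not use formality morphisms. It starts from the extension of graph
cocycles to Batalin--Vilkovisky algebras due to S. Merkulov and T. Willwacher
\cite{MW}. Its last step is an acyclicity argument, suggested by the computation of
the cohomology of the deformed graph complex in \cite{KWZ}.

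Graph cohomology is known to survive in the stable cohomology of polyvector fields on
affine spaces \cite{W-stable}, and in the deformation complex of the wheeled properad
of graded quadratic Poisson structures \cite{KM}. Our Claim \ref{cl:cycles} is a
version of Kontsevich's comparison between graphs and Lie algebra chains
\cite{K-sympl}. The new step in Section \ref{sec:faithful} is the passage to a
projective variety.

\paragraph*{Structure of the paper}
In Section \ref{sec:GC}, we recall the graph complex. In Section \ref{sec:Fed}, we
describe the map $\Theta$ and its linear part. Section \ref{sec:period} is devoted to
the proof of \eqref{intro}, and Section \ref{sec:CY} applies it to Calabi--Yau
varieties. Section \ref{sec:faithful} treats projective spaces and is independent of
Sections \ref{sec:period} and \ref{sec:CY}. Section \ref{sec:examples} contains
examples. Standard facts about Maurer--Cartan elements are collected in Appendix
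\ref{app:MC}.

\subsection{Notation and conventions}

The ground field is $\C$, and $X$ is a smooth connected projective variety of
dimension $d$. We use the Koszul rule of signs, and all commutators are graded.

As in \cite{DRW}, a $p$-vector field has degree $p$. Accordingly, the bracket
$\{\,,\}$ of a \emph{$\Lambda\mathsf{Lie}$-algebra} $(L,D)$ is graded symmetric of
degree $-1$. We regard the deformation complex $\Def(L)$ as the Lie algebra of formal
vector fields on $L[2]$ which vanish at the origin. Its differential is the commutator
with
\[
Q(S)=DS+\tfrac12\{S,S\}\,.
\]

An \emph{Artin algebra} is a finite dimensional dg commutative algebra
$A=\C\oplus\m$, where $\m$ is a nilpotent dg ideal. We call it \emph{graded} if its
differential is zero. The differential of $A$ is tacitly included in the differential
of any tensor product with $A$. A Maurer--Cartan (MC) element is a vector
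$S\in\m\otimes L$ of degree $2$ with $Q(S)=0$. We set $D_S=D+\{S,\ \}$.

\section{Reminder of Kontsevich's graph complex}\label{sec:GC}

Let
\[
\cT=\C[[t^1,\dots,t^d]][\xi_1,\dots,\xi_d]\,,\qquad
\cW=\C[[t^1,\dots,t^d]][dt^1,\dots,dt^d]
\]
be the algebras of polyvector fields and of forms on the formal disc. We give $\xi_a$
degree $1$ and $dt^a$ degree $-1$. The divergence
$\Delta=\sum_a\pa_{t^a}\pa_{\xi_a}$ generates the Schouten bracket:
\begin{equation}\label{BV}
\{v,v'\}=\Delta(vv')-(\Delta v)v'-(-1)^{|v|}v\,\Delta v'\,.
\end{equation}
On $\cW$ we have the de Rham differential $d_t$, the contractions $\iota_v$, and the
Lie derivatives $\Lie_v=[d_t,\iota_v]$. The bijection
\begin{equation}\label{Fourier}
\cT\to\cW\,,\qquad v\mapsto\iota_v(dt^1\cdots dt^d)
\end{equation}
turns multiplication by $v$ into $\iota_v$, the operator $\pa_{\xi_a}$ into
multiplication by $dt^a$, and $\Delta$ into $d_t$.

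Our graphs have labeled vertices and no edges from a vertex to itself. The edges are
ordered, and a permutation of the edges multiplies a graph by its sign. In particular,
a graph with a double edge is zero. A graph $G$ with $N$ vertices defines the
\emph{graph operation}
\[
G(v_1,\dots,v_N)=\mathrm{mult}\Big(\prod_{(ij)\in G}\Delta_{ij}\,
(v_1\otimes\dots\otimes v_N)\Big),\qquad
\Delta_{ij}=\sum_a\big(\pa^{(i)}_{\xi_a}\pa^{(j)}_{t^a}
+\pa^{(j)}_{\xi_a}\pa^{(i)}_{t^a}\big),
\]
where the superscripts indicate tensor factors. Expanding the product gives a sum over
the orientations of $G$. We direct an edge away from the factor which is
differentiated in $\xi$.

A vector of $\GC$ is a sum $\ga=\sum_N\ga_N$, where $\ga_N$ is an $S_N$-invariant
combination of connected graphs with $N$ vertices, all of valency $\ge3$. A graph with
$N$ vertices and $E$ edges has degree $2N-2-E$ and \emph{weight} (or loop order)
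$w=E-N+1$. Since $2E\ge3N$, we have
\begin{equation}\label{edges}
N<E\le3(w-1)\,.
\end{equation}
To $\ga$ we attach the formal vector field
\[
\ga(S)=\sum_N\frac1{N!}\,\ga_N(S,\dots,S)\,.
\]
This gives a map of dg Lie algebras $\GC\to\Def(\cT)$. Thus the differential $\pa$ of
$\GC$ corresponds to the commutator with $\frac12\{S,S\}$. It preserves the weight and
adds one vertex. Let $\GC'\subset\GC$ be the subcomplex spanned by graphs which stay
connected after the removal of any vertex.

\begin{thm}[{\cite[Theorem 1.1, Proposition 9.1]{W}, \cite{CGV}}]\label{thm:W}
The inclusion $\GC'\subset\GC$ is a quasi-isomorphism, $H^{<0}(\GC)=0$, and
$H^0(\GC)\cong\grt$. For odd $n\ge3$, the wheel with $n$ spokes has a non-zero
coefficient in every representative of $\sigma_n$.
\end{thm}

The commutator of $\Delta$ with the operation $G$ is the sum of the operations obtained
by joining two distinct vertices of $G$ with a new edge. So the commutator with the
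linear vector field $\Delta S$ defines an operator $\nabla$ of degree $-1$ on $\GC$. It
preserves $\GC'$ and satisfies $\nabla^2=0$ and $\pa\nabla+\nabla\pa=0$ \cite{MW}. From
now on, $u$ is a variable of degree $2$.

\begin{prop}[\cite{MW}]\label{prop:MW}
Every degree zero cocycle $\ga\in\GC'$ extends to a series
$\ga^u=\ga+u\ga^{(1)}+u^2\ga^{(2)}+\cdots$ with $\ga^{(k)}\in\GC'$ of degree $-2k$ and
$(\pa+u\nabla)\ga^u=0$.
\end{prop}
\begin{proof}
By induction, $\nabla\ga^{(k)}$ is a cocycle of negative degree. By Theorem
\ref{thm:W}, it has the form $-\pa\ga^{(k+1)}$.
\end{proof}

For each $N$, only finitely many terms of $\ga^u$ have $N$ vertices.

\section{The Fedosov resolution and the action of $\GRT$ on $\cM_X$}\label{sec:Fed}

\subsection{Resolutions of polyvector fields and forms}

Let $X^{\mathrm{coord}}$ be the bundle of formal holomorphic coordinate systems on $X$.
The bundle $X^{\mathrm{coord}}/\GL_d$ has contractible fibers, and we fix a $C^\infty$
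section of it. A local lift of this section to $X^{\mathrm{coord}}$ will be called a
\emph{frame}. We denote by $(\cA^{\bul},d)$ the sheaf of complex $C^\infty$ forms.

In a frame, a holomorphic tensor field $f$ has a Taylor expansion $\tau(f)$, which is a
power series in $t$ with $C^\infty$ coefficients. There is a unique element
$\om=\sum_a\om^a\xi_a$, with $\om^a\in\cA^1[[t]]$, such that $d+\{\om,\ \}$ annihilates
the Taylor expansions of holomorphic functions. It satisfies
\begin{equation}\label{MC-om}
d\om+\tfrac12\{\om,\om\}=0\,.
\end{equation}
Under a change of frame, $\om$ transforms as a tensor up to a $1$-form with values in
linear vector fields.

Let $L_X$ (resp. $W_X$) be the space of global $C^\infty$ forms with values in the
associated bundle with fiber $\cT$ (resp. $\cW$). We equip it with the differential
$D=d+\{\om,\ \}$ (resp. $D=d+\Lie_\om$). These are the global sections of the standard
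fine resolutions of $\Tpoly$ and of $\bigoplus_p\Omega^p_X$ by forms with values in
holomorphic jets.

Let us set $\de=D+u\,d_t$ on $W_X[u^{\pm1}]$, and let $R$ be the matrix with the entries
\[
R^a_b=\sum_c\frac{\pa^2\om^a}{\pa t^b\,\pa t^c}\,dt^c\,.
\]
The traces $\tr R^n$ are global elements of $W_X$ of degree zero.

\begin{prop}\label{prop:eps}
The substitution $t^a\mapsto0$, $dt^a\mapsto u^{-1}\om^a|_{t=0}$ defines a
quasi-isomorphism of dg algebras
\[
\ve:\big(W_X[u^{\pm1}],\de\big)\to\big(\cA^{\bul}(X)[u^{\pm1}],d\big).
\]
For a local holomorphic $p$-form $\al$ we have $\ve(\tau\al)=u^{-p}\al$. The class of
$\ve(\tr R^n)$ is a non-zero universal multiple of $u^{-n}\ch_n(X)$.
\end{prop}
\begin{proof}
Let $S$ be an even form with values in $\cT$. By \eqref{BV} and \eqref{Fourier},
\begin{equation}\label{conj}
e^{-\iota_S/u}\,(d+u\,d_t)\,e^{\iota_S/u}
=d+u\,d_t+\Lie_S+u^{-1}\iota_{dS+\frac12\{S,S\}}\,.
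\end{equation}
Hence, in a frame, $e^{\iota_\om/u}$ intertwines $\de$ with $d+u\,d_t$. The map $\ve$ is
$e^{\iota_\om/u}$ followed by the restriction to $t=dt=0$, so it is a chain map. It is
left inverse to the inclusion of $\cA^{\bul}(X)[u^{\pm1}]$, which is a quasi-isomorphism
by the formal Poincar\'e lemma.

For a holomorphic function $f$, the equation $D\tau(f)=0$ at $t=0$ reads
$\ve(d_t\tau f)=u^{-1}df$. This gives the second statement. The part of $\om$ which is
linear in $t$ is a connection on the tangent bundle. By the linear part of
\eqref{MC-om}, its curvature is $\pm u\,\ve(R)$. This gives the last statement.
\end{proof}

\subsection{The map $\Theta$}\label{sec:Theta}

For $\ga\in\GC$, we set
\begin{equation}\label{Theta}
\Theta(\ga)(S)=\ga(\om+S)\,.
\end{equation}
Every argument of $\ga$ is differentiated at least three times. So linear vector fields
do not contribute, and \eqref{Theta} does not depend on the frame. We have $\ga(\om)=0$,
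because $\om$ is linear in $\xi$ and $E>N$. Together with \eqref{MC-om}, this shows that
$\Theta$ is a map of dg Lie algebras $\GC\to\Def(L_X)$.

\begin{remark}\label{rem:compare}
In \cite{DRW}, formula \eqref{Theta} is applied to the sheaf of basic algebraic forms on
$X^{\mathrm{coord}}$ with values in $\cT$. The pullback along our section takes the
canonical connection form to $\om$, so it intertwines the two actions of the graph
complex. Both sheaves resolve $\Tpoly$. By GAGA, the pullback is therefore a
quasi-isomorphism on derived global sections. Thus our $\Theta$ is a model of the map
of \cite{DRW}, and it is independent of the section up to quasi-isomorphism.
\end{remark}

\begin{defi}
The \emph{extended moduli space} $\cM_X$ is the functor which assigns to an Artin
algebra $A$ the set of gauge equivalence classes of MC elements of $\m\otimes L_X$.
\end{defi}

We filter $A\otimes L_X$ by the sum of the $\m$-adic order and the degree in
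$\cA^{\bul}$. This filtration is finite, and $\om+S$ lies in its first step. Hence the
sum \eqref{Theta} is finite and, for $\ga$ of degree zero, the flow of $\Theta(\ga)$ is
polynomial in time. By Appendix \ref{app:MC}, the flows of cocycles act on $\cM_X$ and
the flows of coboundaries act trivially. We obtain an action of $\GRT=\exp H^0(\GC)$ on
$\cM_X$, in which $g=\exp[\ga]$ acts by the time one flow of $\Theta(\ga)$.

\subsection{The linear part of $\Theta$}\label{sec:linear}

The following observation is due to \cite[Section 8]{DRW}. We include a short proof.

\begin{claim}\label{cl:wheel}
Let $G$ be a graph of $\GC'$ with $n+1$ vertices. Suppose that $G$ is oriented so that
each of the first $n$ vertices has at most one outgoing edge. Then $G$ is a wheel whose
hub is the last vertex. Its spokes are directed away from the hub, and its rim is
oriented cyclically.
\end{claim}
\begin{proof}
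Let $E_1$ be the number of edges among the first $n$ vertices, and let $E_2$ be the
valency of the last vertex. Then $E_1\le n$ by assumption, and $E_2\le n$ because there
are no double edges. Counting valencies, we get $3n\le2E_1+E_2$. So all these
inequalities are equalities. Each of the first $n$ vertices is therefore trivalent, is
joined to the last vertex, and is the source of exactly one of the $E_1$ edges. These
edges form a union of oriented cycles, and there is only one cycle by the definition of
$\GC'$.
\end{proof}

A wheel has degree zero. It vanishes in $\GC$ for even $n$. For odd $n$, the two
orientations of the rim are exchanged by a reflection and give equal contributions.
Hence, for $\ga\in\GC'$, the linear part of $\Theta(\ga)$ is the operator
\begin{equation}\label{linear}
\sum_{n\ge3\ \mathrm{odd}}\la_n\,\tr R^n\Big|_{dt^c=\pa_{\xi_c}}\,,
\end{equation}
where $\la_n$ is a non-zero universal multiple of the coefficient in $\ga$ of the wheel
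with $n$ spokes. Let $c_n(\ga)$ be the product of $\la_n$ and the universal constant from
Proposition \ref{prop:eps}, so that
\begin{equation}\label{cn}
\la_n\,[\ve(\tr R^n)]=c_n(\ga)\,u^{-n}\ch_n(X)\,.
\end{equation}
The functionals $c_n$ vanish on coboundaries, since every edge of a wheel lies in a
triangle. They also vanish on commutators \cite[Section 8]{DRW}. So
$c_n(\exp[\ga])=c_n(\ga)$ defines additive characters of $\GRT$. By Theorem \ref{thm:W},
the sequence $(c_3(g),c_5(g),\dots)$ can be arbitrary.

\section{The period map is $\GRT$-equivariant}\label{sec:period}

Let $\cH=H^{\bul}(X,\C)[u^{\pm1}]$. We identify $\cH$ with the cohomology of
$(W_X[u^{\pm1}],\de)$ by means of $\ve$. For an MC element $S\in\m\otimes L_X$, we set
$\de_S=\de+\Lie_S$. Applying \eqref{conj} to $\om$ and to $\om+S$, we get a chain map
\begin{equation}\label{expS}
e^{\iota_S/u}:\big(A\otimes W_X[u],\de_S\big)\to\big(A\otimes W_X[u^{\pm1}],\de\big).
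\end{equation}

\begin{defi}[cf. \cite{Bar}]
The \emph{period} of $S$ is the image $\Per(S)\subset H^{\bul}(A)\otimes\cH$ of the map
induced by \eqref{expS} on cohomology.
\end{defi}

For $A=\C$, the source of \eqref{expS} computes the hypercohomology of
$\bigoplus_{p\in\mathbb{Z}}u^{-p}\,\Omega_X^{\ge p}$. Hence
$\Per(0)=\bigoplus_p u^{-p}F^p$, where $F$ is the Hodge filtration.

\begin{thm}\label{thm:period}
Let $X$ be a smooth complex projective variety and $A$ be an Artin algebra. The period
of an MC element depends only on its class in $\cM_X(A)$. For all $S\in\cM_X(A)$ and
$g\in\GRT$, we have
\[
\Per(g\cdot S)=\hG_g(X)\cdot\Per(S)\,,
\]
where $\hG_g(X)\in\cH$ is the class defined in \eqref{intro}.
\end{thm}

\begin{cor}
The commutator subgroup of $\GRT$ preserves every fiber of the period map. The image of
the period map is stable under multiplication by $\exp(c\,u^{-n}\ch_n(X))$ for every
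$c\in\C$ and every odd $n\ge3$. \qed
\end{cor}

We prove Theorem \ref{thm:period} in Section \ref{sec:proof-period}. Graphs act on
polyvector fields, whereas periods are defined using forms. So we first place both in one
algebra of polyvector fields.

\subsection{Forms as polyvector fields in one more variable}

We add a coordinate $z$, with the dual odd variable $\zeta$, and consider the algebra
$\cT[\zeta,e^{-z}]/(e^{-2z})$. All partial derivatives act on it, and hence so do the
graph operations in $d+1$ variables. The divergence for the volume form
$e^z\,dt^1\cdots dt^d\,dz$ is
\[
\wt\Delta=\Delta+\pa_z\pa_\zeta+\pa_\zeta\,.
\]
It has square zero and generates the Schouten bracket as in \eqref{BV}. One may think of
$e^z$ as the fiber coordinate on the canonical bundle. We will use the subspaces
\[
\wt\cT=\cT[\zeta]\qquad\text{and}\qquad\cT\cdot e^{-z}\zeta\,.
\]
We identify the second one with $\cW$ by \eqref{Fourier}. The resulting constant shift of
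degrees plays no role.

\begin{claim}\label{cl:aux}
\begin{itemize}
\item[{\bf i)}] On $\wt\cT$ we have $[\wt\Delta,\zeta]=1$. The map
$v\mapsto\wt v=v-\zeta\Delta v$ is an isomorphism of $\Lambda\mathsf{Lie}$-algebras from
$\cT$ to the kernel of $\wt\Delta$ in $\wt\cT$.
\item[{\bf ii)}] On $\cW$, the operator $\wt\Delta$ equals $d_t$, multiplication by
$\wt v$ equals $\iota_v$, and $\{\wt v,\ \}$ equals $\Lie_v$.
\item[{\bf iii)}] Graph operations preserve $\wt\cT$ and commute with the projection
$\wt\cT\to\cT$, $\zeta\mapsto0$. A graph operation with one argument in $\cW$ and the
others in $\wt\cT$ takes values in $\cW$. It vanishes if two arguments lie in $\cW$.
\end{itemize}
\end{claim}
\begin{proof}
On $\wt\cT$ we have $\wt\Delta(v+\zeta v')=\Delta v+v'-\zeta\Delta v'$. This gives the
commutator and the kernel. The kernel is closed under the bracket, and the projection
$\zeta\mapsto0$ maps it bijectively to $\cT$ and preserves brackets. This proves {\bf i)}.

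The operator $\pa_z+1$ annihilates $\cW$, so $\wt\Delta=\Delta$ there. Multiplication by
$\zeta$ also annihilates $\cW$. Since $\wt\Delta\wt v=0$, the operator $\{\wt v,\ \}$ is
the commutator of $\wt\Delta$ with multiplication by $\wt v$. This proves {\bf ii)}.

An edge can remove $\zeta$ from one argument only if it differentiates another argument
in $z$. Elements of $\wt\cT$ do not depend on $z$, which gives the first two statements of
{\bf iii)}. The last one holds because $e^{-2z}=0$.
\end{proof}

We let $\GL_d$ act on $t$ linearly and on $z$ by translations, so that
$e^z\,dt^1\cdots dt^d\,dz$ is invariant. This action commutes with $\wt\Delta$ and with
graph operations. A linear vector field $v$ acts through $\{\wt v,\ \}$.

Let $\wt L_X$ be the space of global forms with values in the associated bundle with fiber
$\wt\cT$. By Claim \ref{cl:aux}, the lift $\wt\om$ satisfies \eqref{MC-om} and
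$\wt\Delta\wt\om=0$. Hence
\[
B=(\wt L_X\oplus W_X)[u]\,,\qquad\de=d+\{\wt\om,\ \}+u\wt\Delta
\]
is a dg $\Lambda\mathsf{Lie}$-algebra. On $W_X[u]$, this $\de$ is the differential
introduced earlier. The space $B$ is also a commutative algebra, and
\begin{equation}\label{Leibniz}
\de(ff')=(\de f)f'+(-1)^{|f|}f\,\de f'+u\{f,f'\}\,.
\end{equation}

\begin{claim}\label{cl:acyclic}
The complex $(\wt L_X[u^{\pm1}],\de)$ is contractible. The substitution $\zeta=u=0$ is a
quasi-isomorphism of dg $\Lambda\mathsf{Lie}$-algebras $\wt L_X[u]\to L_X$, and
$S\mapsto\wt S$ is a right inverse to it.
\end{claim}
\begin{proof}
On $\wt L_X[u]$ we have $[\de,\zeta]=u$. So $u^{-1}\zeta$ is a contracting homotopy. By
Claim \ref{cl:aux}, the cohomology of $\wt L_X[u]$ with respect to $u\wt\Delta$ is
$\ker\wt\Delta\cong L_X$, placed at $u^0$. The second statement follows, because the
filtration by the degree in $\cA^{\bul}$ is finite.
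\end{proof}

Let $\Sigma\in\m\otimes\wt L_X[u]$ be an MC element and $\de_\Sigma=\de+\{\Sigma,\ \}$. As
in \eqref{conj}, we have
\begin{equation}\label{conj2}
\de\big(e^{\Sigma/u}f\big)=e^{\Sigma/u}\,\de_\Sigma f\,,\qquad f\in A\otimes B\,.
\end{equation}
We define $\Per(\Sigma)$ as the set of classes $[e^{\Sigma/u}\al]$, where $\al$ runs over
the $\de_\Sigma$-cocycles in $A\otimes W_X[u]$. By Claim \ref{cl:aux},
$\Per(\wt S)=\Per(S)$.

\begin{claim}\label{cl:gauge}
Gauge equivalent MC elements of $\m\otimes\wt L_X[u]$ have the same period.
\end{claim}
\begin{proof}
Along a gauge flow $\dot\Sigma=\de_\Sigma\la$, the equation $\dot\al=\{\la,\al\}$
transports cocycles bijectively to cocycles. For such a family of cocycles, equations
\eqref{Leibniz} and \eqref{conj2} give
\[
\frac{d}{ds}\big(e^{\Sigma/u}\al\big)
=u^{-1}e^{\Sigma/u}\big((\de_\Sigma\la)\,\al+u\{\la,\al\}\big)
=\de\big(u^{-1}e^{\Sigma/u}\la\,\al\big).
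\]
So the class of $e^{\Sigma/u}\al$ is constant.
\end{proof}

\subsection{The proof of Theorem \ref{thm:period}}\label{sec:proof-period}

The first statement follows from Claim \ref{cl:gauge}. Let $g=\exp[\ga]$ with
$\ga\in\GC'$, and let $\ga^u$ be given by Proposition \ref{prop:MW}. We consider the formal
vector field
\[
V(\Phi)=\ga^u(\wt\om+\Phi)
\]
on $B$. As in Section \ref{sec:Theta}, it does not depend on the frame and vanishes at the
origin. The operators $d$ and $\pa_\zeta$ are derivations of all graph operations. Hence
the commutator of $V$ with $Q(\Phi)=\de\Phi+\frac12\{\Phi,\Phi\}$ is the vector field
attached to $(\pa+u\nabla)\ga^u$. Thus
\begin{equation}\label{QV}
[Q,V]=0\,.
\end{equation}
Let us write $\Phi=\Sigma+\al$ according to the two summands of $B$. By Claim \ref{cl:aux},
\[
V(\Sigma+\al)=V(\Sigma)+V'_\Sigma\,\al\,,
\]
where $V(\Sigma)$ lies in the first summand and $V'_\Sigma$ is a linear operator on the
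second one.

\medskip\noindent
\emph{The operator $V'_0$.}
The element $\wt\om$ is linear in $(\xi,\zeta)$, so Claim \ref{cl:wheel} applies. Only
wheels contribute to $V'_0$, and they do not occur in $\ga^{(k)}$ for $k\ge1$. Every edge
of a contributing oriented wheel ends at a copy of $\wt\om$, which does not depend on $z$.
So $z$ and $\zeta$ play no role, and $V'_0$ is given by \eqref{linear}. Under
\eqref{Fourier}, it becomes multiplication by $\sum\la_n\tr R^n$. By \eqref{cn}, it acts on
$\cH$ as multiplication by
\[
C=\sum_nc_n(\ga)\,u^{-n}\ch_n(X)\,.
\]

\medskip\noindent
\emph{Exponential coordinates.}
On $B[u^{-1}]$, we make the formal change of variables $\Phi\mapsto u(e^{\Phi/u}-1)$. Since
the product of two elements of $\cW$ is zero, the new variables are
\[
a=u\,(e^{\Sigma/u}-1)\,,\qquad b=e^{\Sigma/u}\al\,.
\]
We have $\de(u\,e^{\Phi/u})=e^{\Phi/u}Q(\Phi)$. So in the new variables $Q$ is the linear
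vector field $\de$. The second component of $V$ takes the form
\begin{equation}\label{bdot}
\dot b=V'_0\,b+\sum_{k\ge1}V_k(a,\dots,a;b)\,,
\end{equation}
where $V_k$ is a multilinear map with $k$ arguments in $\wt L_X[u^{\pm1}]$ and one argument
in $W_X[u^{\pm1}]$. Since $Q$ is linear, equation \eqref{QV} says that \emph{every $V_k$ is
a chain map for $\de$}.

\medskip\noindent
\emph{The flow.}
Let $S\in\m\otimes L_X$ be an MC element and $\al_0\in A\otimes W_X[u]$ be a
$\de_S$-cocycle. We solve the equations
\[
\dot\Sigma_s=V(\Sigma_s)\,,\qquad\dot\al_s=V'_{\Sigma_s}\al_s\,,\qquad\Sigma_0=\wt S\,.
\]
The solutions are polynomial in $s$, by the filtration argument of Section \ref{sec:Theta}.
By \eqref{QV} and Appendix \ref{app:MC}, each $\Sigma_s$ is an MC element, and
$\al_0\mapsto\al_s$ is a bijection from $\de_{\Sigma_0}$-cocycles to
$\de_{\Sigma_s}$-cocycles in $A\otimes W_X[u]$.

The corresponding elements $a_s$ and $b_s$ are $\de$-closed. By Claim \ref{cl:acyclic},
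$a_s$ is exact. Therefore all the terms with $k\ge1$ in \eqref{bdot} are exact, and
\begin{equation}\label{ODE}
\frac{d}{ds}[b_s]=C\,[b_s]\,.
\end{equation}
It follows that $\Per(\Sigma_s)=e^{sC}\Per(S)$.

Finally, the projection $\zeta=u=0$ takes $V$ to $\Theta(\ga)$, by Claim \ref{cl:aux}. So
it takes $\Sigma_s$ to the trajectory $S_s$ of $\Theta(\ga)$ through $S$. This projection is
a quasi-isomorphism, and hence $\Sigma_s$ is gauge equivalent to $\wt{S_s}$. By Claim
\ref{cl:gauge},
\begin{equation}\label{final}
\Per(S_s)=e^{sC}\Per(S)\,.
\end{equation}
For $s=1$, this is the desired statement. \qed

\begin{remark}\label{rem:dual}
Equation \eqref{ODE} is an identity between polynomials in $s$. So the proof of
\eqref{final} remains valid over $A[\epsilon]/(\epsilon^2)$ with $s=\epsilon$.
\end{remark}

\section{Application: the action on Calabi--Yau varieties}\label{sec:CY}

We fix a splitting $H^k(X,\C)=\bigoplus_{p+q=k}I^{p,q}$ of the Hodge filtration such that
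\begin{equation}\label{split}
\ch_n(X)\cdot I^{p,q}\subset I^{p+n,q+n}\,.
\end{equation}
For example, one may take the Hodge decomposition. Let $I=\bigoplus u^{-p}I^{p,q}$. Then
$\cH=I[u^{\pm1}]$ and $\Per(0)=I[u]$. We set $\cH_-=u^{-1}I[u^{-1}]$.

\begin{prop}\label{prop:transverse}
For every graded Artin algebra $A$ and every $S\in\cM_X(A)$, we have
$A\otimes\cH=\Per(S)\oplus(A\otimes\cH_-)$.
\end{prop}
\begin{proof}
We consider the spectral sequences of the $\m$-adic filtrations on both sides of
\eqref{expS}. On the first page, \eqref{expS} induces the map
\[
\gr A\otimes H^{\bul}(W_X[u],\de)\to\gr A\otimes\cH\,.
\]
Since the Hodge to de Rham spectral sequence degenerates, this map is injective with image
$\gr A\otimes I[u]$. The spectral sequence of the target degenerates at the first page. By
injectivity, so does the spectral sequence of the source. Thus
$\gr\Per(S)=\gr A\otimes I[u]$, and the proposition follows.
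\end{proof}

For the rest of this section, $X$ is \emph{Calabi--Yau}, by which we mean that it has a
holomorphic volume form $\vol$. All Artin algebras will be graded. Let
$H=H^{\bul}(X,\Tpoly)$. We use the isomorphisms
\[
H\cong\bigoplus_{p,q}H^q(X,\Omega^p_X)\cong I\,,
\]
where the first one is $v\mapsto\iota_v\vol$. The unit $\mathbf 1\in H$ corresponds to
$u^{-d}[\vol]$. As in \eqref{Fourier}, multiplication by $u^{-n}\ch_n(X)$ on $I$
corresponds to the contraction with $\ch_n(X)\in H^n(X,\Omega^n_X)$. We denote this
contraction by $\mathsf{ch}_n:H\to H$.

By Proposition \ref{prop:transverse}, the space $\Per(S)$ contains a unique vector of the
form
\begin{equation}\label{J}
J(S)=\mathbf 1+u^{-1}x(S)+u^{-2}J_2(S)+\cdots\,,\qquad x(S),\,J_k(S)\in\m\otimes H\,.
\end{equation}
We recall from \cite{Bar} why $x$ is a system of coordinates on $\cM_X$.

By \cite{BK}, the $\Lambda\mathsf{Lie}$-algebra $L_X$ is quasi-isomorphic to $H$ with the
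zero differential and the zero bracket. So $\cM_X$ is a smooth formal graded manifold with
tangent space $H$, and it suffices to compute $x(S)$ for $\m^2=0$. In this case, the proof of
Proposition \ref{prop:transverse} gives a $\de_S$-cocycle $\tau(\vol)+\al$ with
$\al\in\m\otimes W_X[u]$. Its image under \eqref{expS} is
\[
\tau(\vol)+u^{-1}\big(\iota_S\tau(\vol)+u\al\big).
\]
The expression in parentheses is a $\de$-cocycle. Its class lies in $\m\otimes I[u]$ and has
the constant term $[S]$. Since $\m\otimes I[u]\subset\Per(S)$, we get $x(S)=[S]$. Hence $x$
is an isomorphism from $\cM_X$ to the formal neighborhood of zero in $H[2]$.

The components of $x$ are the \emph{flat coordinates}. In these coordinates, the Frobenius
structure of \cite{Bar}, \cite{BK} has the product $\pa_i\circ\pa_j=\pa_i\pa_jJ_2$ and the
constant metric $\langle v,v'\rangle=\int_X(\iota_{vv'}\vol)\wedge\vol$. At the origin, the
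product is the cup product.

\begin{thm}\label{thm:CY}
Let $X$ be a projective Calabi--Yau variety.
\begin{itemize}
\item[{\bf i)}] In flat coordinates, every $g\in\GRT$ acts on $\cM_X$ by the linear map
\begin{equation}\label{lin-g}
\exp\Big(\sum_{n\ge3\ \mathrm{odd}}c_n(g)\,\mathsf{ch}_n\Big).
\end{equation}
\item[{\bf ii)}] These maps are automorphisms of the Frobenius manifold $\cM_X$.
\item[{\bf iii)}] For a degree zero cocycle $\ga\in\GC$, the class of $\Theta(\ga)$ in
$H^0(\Def(L_X))$ corresponds to the linear vector field $\sum c_n(\ga)\,\mathsf{ch}_n$ in
flat coordinates. It is zero if and only if $c_n(\ga)\ch_n(X)=0$ for all $n$. In particular,
it is zero for all $[\ga]\in[\grt,\grt]$.
\end{itemize}
\end{thm}
\begin{proof}
By \eqref{split}, multiplication by $\hG_g(X)$ preserves $I$, where it acts as
\eqref{lin-g}. It therefore preserves $\cH_-$. It also fixes $\mathbf 1$, because
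$\mathsf{ch}_n$ lowers the polyvector degree. By Theorem \ref{thm:period}, the vector
$\hG_g(X)J(S)$ lies in $\Per(g\cdot S)$, and it has the form \eqref{J}. Hence
\[
J(g\cdot S)=\hG_g(X)\,J(S)\,.
\]
The coefficient of $u^{-1}$ gives {\bf i)}. The coefficient of $u^{-2}$ shows that $J_2$
commutes with the linear map \eqref{lin-g}. So this map preserves the product $\circ$. In
particular, it preserves the cup product. It does not change the component of a vector in
$H^d(X,\wedge^dT_X)$, and hence it preserves the metric. This proves {\bf ii)}.

Let $S(x)$ be the universal MC element in flat coordinates. Let $Y$ be the vector field which
corresponds to $[\Theta(\ga)]$ (see Appendix \ref{app:MC}). For $\epsilon^2=0$, the element
$S(x)+\epsilon\,\Theta(\ga)(S(x))$ is gauge equivalent to $S(x+\epsilon Y(x))$. By Remark
\ref{rem:dual} and the argument above, its flat coordinate is
$x+\epsilon\sum c_n(\ga)\,\mathsf{ch}_n(x)$. Thus $Y=\sum c_n(\ga)\,\mathsf{ch}_n$. On $I$,
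this operator is multiplication by $C$, and it sends $1\in H^0(X,\C)$ to $C$. So it vanishes
exactly when $C=0$. This proves {\bf iii)}.
\end{proof}

\section{$\GRT$ acts faithfully on the extended moduli of projective spaces}
\label{sec:faithful}

We have $H^{>0}(\bbP^d,\Tpoly)=0$ by Bott's theorem. So the contractions with the Chern
character vanish, and $\GRT$ acts trivially on the tangent space of $\cM_{\bbP^d}$. The
nonlinear action behaves very differently.

\begin{thm}\label{thm:faithful}
Let $w\ge3$, $d\ge9(w-1)$ and $X=\bbP^d$.
\begin{itemize}
\item[{\bf i)}] Let $\ga\in\GC$ be a cocycle of any degree whose component of weight $w$ is
not exact. Then $\Theta(\ga)$ is not exact in $\Def(L_X)$.
\item[{\bf ii)}] Let $g\in\GRT$, and suppose that $w$ is the lowest weight which occurs in
$\log g$. Then $g\cdot S\neq S$ for some Artin algebra $A$ and some $S\in\cM_X(A)$.
\end{itemize}
\end{thm}

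\begin{cor}
The map $H^{\bul}(\GC)\to\prod_dH^{\bul}(\Def(L_{\bbP^d}))$ is injective, and $\GRT$ acts
faithfully on the collection of the spaces $\cM_{\bbP^d}$. \qed
\end{cor}

We prove Theorem \ref{thm:faithful} in Section \ref{sec:proof-faithful}. It relies on two
claims, which we present first.

Let $M=3(w-1)$ and $\cP=\C[t^1,\dots,t^M,\xi_1,\dots,\xi_M]\subset\cT$. The monomials of
total degree $\ge3$ span a $\Lambda\mathsf{Lie}$-subalgebra $\ma\subset\cP$. For a
combination $\ga$ of graphs with $N$ vertices, we set
\[
\vf_\ga(v_1,\dots,v_N)=\ga(v_1,\dots,v_N)\big|_{t=\xi=0}\,,\qquad v_i\in\ma\,.
\]
The bracket with an element of $\ma$ vanishes at $t=\xi=0$. Hence $\ga\mapsto\vf_\ga$ is a
chain map from $\GC$ to the Chevalley--Eilenberg complex $(C^{\bul}(\ma,\C),d_{CE})$.

\begin{claim}\label{cl:cycles}
Let $\ga\in\GC$ be a cocycle of weight $w$ with $N$ vertices. If $\vf_\ga$ is exact, then so
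is $\ga$.
\end{claim}
\begin{proof}
In the commutative algebra $\cP^{\otimes N}$, we consider the odd elements
\[
p_a^{ij}=(t^a)^{(i)}\,\xi_a^{(j)}+(t^a)^{(j)}\,\xi_a^{(i)}\,.
\]
For a graph $G$ with the edges $(i_1j_1),\dots,(i_Ej_E)$, where $E\le M$, we set
\[
z_G=\frac{(M-E)!}{2^E\,M!}\sum_{a_1,\dots,a_E\ \mathrm{distinct}}
p_{a_1}^{i_1j_1}\cdots p_{a_E}^{i_Ej_E}\,.
\]
This expression is antisymmetric in the edges and equivariant under relabeling of the
vertices. In each summand, a given index $a$ occurs in at most one factor. Hence
$\Delta_{ij}z_G=\pm z_{G\setminus(ij)}$ if $(ij)$ is an edge of $G$, and $\Delta_{ij}z_G=0$
otherwise.

Let us call $G$ \emph{admissible} if it is connected, has weight $w$, has no double edges,
and has all valencies $\ge3$. By \eqref{edges}, $z_G$ is then defined, and it lies in a tensor
power of $\ma$. The formula for $\Delta_{ij}z_G$ has two consequences.
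\begin{itemize}
\item[(a)] $\vf_G(z_G)=\pm1$, and $\vf_{G'}(z_G)=0$ if $G'$ has a different set of edges.
\item[(b)] The bracket of the $i$-th and $j$-th tensor factors of $z_G$ is $\pm z_{G/(ij)}$ if
$(ij)$ is an edge, and is zero otherwise.
\end{itemize}
In (b), the contracted graph $G/(ij)$ is either admissible or has a double edge. In the second
case $z_{G/(ij)}=0$.

Now let $\vf_\ga=d_{CE}\psi$, where $\psi$ has $N-1$ arguments. By (a), there is a unique
combination $\eta$ of admissible graphs with $N-1$ vertices such that $\vf_\eta(z_G)=\psi(z_G)$
for all such graphs $G$. Since $\psi$ is symmetric, $\eta$ lies in $\GC$. By (b), for every
admissible $G$ with $N$ vertices,
\[
\vf_\ga(z_G)=(d_{CE}\psi)(z_G)=(d_{CE}\vf_\eta)(z_G)=\vf_{\pa\eta}(z_G)\,.
\]
Using (a) once more, we conclude that $\ga=\pa\eta$.
\end{proof}

Many elements of $\ma$ have poles at infinity. We will remove these poles by multiplying with
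powers of a constant bivector field in additional variables. Since $d\ge3M$, we can set
\[
q=\sum_{i=1}^M\xi_{M+2i-1}\,\xi_{M+2i}\,,\qquad\text{so that}\qquad
q^M=M!\,\xi_{M+1}\cdots\xi_{3M}\,.
\]
For a monomial $v\in\ma$ of degree $k$ in $t$ and degree $l$ in $\xi$, we define
\[
\rho(v)=q^{\,2k+l-3}\,v\,.
\]
Let $\ell:\cT\to\C$ be the coefficient of the monomial $\xi_{M+1}\cdots\xi_{3M}$, divided by
$M!$. We regard $t^1,\dots,t^d$ as affine coordinates on $\bbP^d$ centered at a point $o$. In
this way, $L_0=H^0(\bbP^d,\Tpoly)$ becomes a subalgebra of $\cT$.

\begin{claim}\label{cl:embed}
The map $\rho$ takes values in $L_0$ and preserves parity and brackets. The assignment
$\Psi\mapsto\ell\circ\Psi\circ(\rho\otimes\dots\otimes\rho)$ is a map of
$\mathbb{Z}/2$-graded complexes
\[
C^{\bul}(L_0,\cT)\to C^{\bul}(\ma,\C)\,.
\]
It sends the operation of a graph $G$ to $\vf_G$ if $G$ has weight $w$, and to zero otherwise.
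\end{claim}
\begin{proof}
Every monomial of $\rho(v)$ has degree $k$ in $t$ and degree $4k+3l-6\ge k$ in $\xi$. So it is
a product of vector fields of the form $t^a\xi_b$ and $\xi_b$, all of which are regular on
$\bbP^d$.

The elements $\rho(v)$ do not depend on $t^a$ for $a>M$. Therefore $q$ behaves as a scalar in
all graph operations on such elements. The bracket lowers both $k$ and $l$ by one, so the
exponent $2k+l-3$ is additive, and $\rho$ preserves brackets.

Every monomial of $\{\rho(v),v'\}$, with $v'\in\cT$, contains a variable of $\cP$. So $\ell$
annihilates such brackets, and the assignment is a chain map.

Finally, let $G$ have $N$ vertices and $E$ edges. For monomials $v_i$, the number
$\vf_G(v_1,\dots,v_N)$ vanishes unless $\sum k_i=\sum l_i=E$. Hence
\[
\ell\big(G(\rho v_1,\dots,\rho v_N)\big)=\ell\big(q^{3(E-N)}\big)\,\vf_G(v_1,\dots,v_N)\,.
\]
The first factor on the right is $1$ if $E-N=w-1$, and $0$ otherwise.
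\end{proof}

\subsection{The proof of Theorem \ref{thm:faithful}}\label{sec:proof-faithful}

Claims \ref{cl:cycles} and \ref{cl:embed} together give the following statement.
\begin{itemize}
\item[$(*)$] If the weight $w$ component of a cocycle $\ga\in\GC$ is not exact, then the
restriction of $\ga$ to $L_0$ is not exact in $C^{\bul}(L_0,\cT)$.
\end{itemize}

By Remark \ref{rem:compare}, we may assume that a frame at $o$ is given by the affine
coordinates $t^a$. Restriction of forms to the point $o$ is a map of dg
$\Lambda\mathsf{Lie}$-algebras $\ev:L_X\to\cT$, where $\cT$ has the zero differential. This
restriction annihilates the $1$-form $\om$. So it intertwines $\Theta(\ga)$ with the vector
field $\ga(S)$ on $\cT$. The Taylor expansion $\tau:L_0\to L_X$ is also a map of dg
$\Lambda\mathsf{Lie}$-algebras, and $\ev\circ\,\tau$ is the inclusion $L_0\subset\cT$.

Composition with $\tau$ and $\ev$ is therefore a chain map $\Def(L_X)\to C^{\bul}(L_0,\cT)$
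which sends $\Theta(\ga)$ to the restriction of $\ga$. So $(*)$ implies {\bf i)}.

To prove {\bf ii)}, we write $g=\exp[\ga]$, where $\ga$ has no terms of weight less than $w$.
Its component of weight $w$ is $\ga_N$ with $N=w+1$, and it is not exact. Let
\[
A=C^{\bul}(L_0,\C)\big/C^{>N}(L_0,\C)\,,
\]
where the superscript is the number of arguments. This is an Artin algebra, since $L_0$ is
finite dimensional. The identity map of $L_0$ defines an MC element $\pi\in\m\otimes L_0$, and
we set $S=\tau(\pi)$. Since $\m^{N+1}=0$, we have
\[
\ev(g\cdot S)=\pi+\ga_N(\pi)\,,\qquad\ga_N(\pi)\in\m^N\otimes\cT\,.
\]
Suppose that $g\cdot S$ is gauge equivalent to $S$. By \eqref{gauge}, there is
$\la\in\m\otimes\cT$ such that
\[
\ga_N(\pi)=\frac{e^{\ad_\la}-1}{\ad_\la}\,D_\pi\la\,.
\]
The operator in front of $D_\pi\la$ is invertible and is the identity on $\m^N\otimes\cT$.
Hence $\ga_N(\pi)=D_\pi\la$. But $(\m\otimes\cT,D_\pi)$ is the part of $C^{\bul}(L_0,\cT)$ with
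$1,\dots,N$ arguments. So $\ga_N$ is exact in $C^{\bul}(L_0,\cT)$, which contradicts $(*)$.
\qed

\begin{remark}
No single projective variety $X$ gives an injective map $\grt\to H^0(\Def(L_X))$. Indeed, by
homotopy transfer, the target is a subquotient of the Lie algebra of even formal vector fields
on the finite dimensional superspace $H^{\bul}(X,\Tpoly)$. Passing to points with values in a
large Grassmann algebra, we embed this Lie algebra into that of formal vector fields on an
ordinary affine space. The latter satisfies a non-trivial polynomial identity \cite{Raz},
whereas $\grt$ contains a free Lie algebra of rank two \cite{Br}.
\end{remark}

\section{Examples}\label{sec:examples}

\subsection{Calabi--Yau threefolds}
Here $\ch_3(X)=c_3(X)/2$, and the higher components vanish. By Theorem \ref{thm:CY}, the whole
group $\GRT$ acts through the one-parameter group $\exp(s\,\mathsf{ch}_3)$. In flat
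coordinates, this group adds a multiple of the coordinate on $H^0(X,\wedge^3T_X)$ to the
coordinate on $H^3(X,\mathcal{O}_X)$. The action is trivial if and only if the Euler
characteristic of $X$ is zero.

\subsection{Abelian and holomorphic symplectic varieties}
The tangent bundle of such a variety is self-dual, so all odd components of the Chern character
vanish. Hence $\Theta(\ga)$ is exact for every degree zero cocycle $\ga$, and $\GRT$ acts
trivially on $\cM_X$.

A K3 surface shows that part {\bf ii)} of Theorem \ref{thm:CY} has no analogue for even
components. Let $\pi$ be a non-zero holomorphic bivector field on it. Then $\pi^2=0$, while
$\pi\cdot\mathsf{ch}_2(\pi)\neq0$. So $\mathsf{ch}_2$ is not even a derivation of the cup
product.

\subsection{Calabi--Yau hypersurfaces}
Let $X\subset\bbP^{d+1}$ be a smooth hypersurface of degree $d+2$ with the hyperplane class $h$.
Then
\[
\ch_n(X)=\big((d+2)-(d+2)^n\big)\frac{h^n}{n!}\neq0\qquad\text{for }2\le n\le d\,.
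\]
So an element $g\in\GRT$ acts trivially on the extended moduli of all projective Calabi--Yau
varieties if and only if $c_n(g)=0$ for all odd $n\ge3$. According to the recent preprints
\cite{OAI} and \cite{W-DD}, the Lie algebra $\grt$ is freely generated by the elements
$\sigma_n$. Granting this result, which we use nowhere else, these $g$ form exactly the closed
commutator subgroup. Thus Calabi--Yau varieties detect precisely the abelianization of $\GRT$,
while projective spaces detect the whole group.

\appendix

\section{Maurer--Cartan elements and formal vector fields}\label{app:MC}

We list the standard facts used above. For details, see \cite{K-def} and \cite{Man}. Let $(L,D)$
be a dg $\Lambda\mathsf{Lie}$-algebra and $A$ be an Artin algebra.

\paragraph*{Gauge equivalence}
Two MC elements are gauge equivalent if they are joined by a solution of $\dot S=D_S\la$, where
$\la\in\m\otimes L$ has degree $1$ and depends polynomially on time. One can always choose $\la$
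to be constant. Then the end point is
\begin{equation}\label{gauge}
S+\frac{e^{\ad_\la}-1}{\ad_\la}\,D_S\la\,,\qquad\ad_\la=\{\la,\ \}\,.
\end{equation}
A quasi-isomorphism induces a bijection on gauge equivalence classes.

\paragraph*{Flows}
Let $V\in\Def(L)$ be a degree zero cocycle whose flow is polynomial in time. This flow commutes
with $Q$. So it preserves MC elements and gauge equivalence. Along a trajectory $S_s$ of MC
elements, its linearization is an isomorphism of complexes
$(A\otimes L,D_{S_0})\to(A\otimes L,D_{S_s})$. If $V=[Q,U]$, then $V(S)=\pm D_S\,U(S)$ for every
MC element $S$. In this case the flow preserves each gauge equivalence class.

\paragraph*{The unobstructed case}
Suppose that $L$ is quasi-isomorphic to a finite dimensional graded space $H$ with the zero
differential and the zero bracket. Let $\mathfrak n$ be the maximal ideal in the algebra of formal
functions on $H[2]$. An $L_\infty$ quasi-isomorphism from $H$ to $L$ is given by an MC element
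$S(x)\in\mathfrak n\,\widehat\otimes\,L$. This element is universal over graded Artin algebras.
The maps
\[
\Def(L)\longrightarrow\big(\mathfrak n\,\widehat\otimes\,L,\,D_{S(x)}\big)\longleftarrow\Def(H)
\]
are quasi-isomorphisms. Here the first map evaluates a vector field at $S(x)$, and the second one
differentiates $S(x)$ along a vector field. They identify $H^{\bul}(\Def(L))$ with the space of
formal vector fields on $H[2]$ which vanish at the origin.

\end{document}
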